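# Constant-congestion routing of symmetric demands in general digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polylogarithmic approximation with constant congestion for maximum disjoint paths with symmetric demands in arbitrary digraphs. This settles a problem of Chekuri and Ene, previously solved only for planar and minor-free digraphs. The main step shows that any N/polylog N pairs in a well-linked set of size N can be routed with constant congestion. We also obtain bounds, optimal up to polylogarithmic factors, for brambles, cycle packings and linkages of constant congestion.

## 1. Introduction

A family of subgraphs has *congestion* c if each vertex lies in at most c of them. An instance of **Sym-Dir-NDP** is a digraph with k pairs {sᵢ,tᵢ}. Routing a pair means choosing both an sᵢ→tᵢ path and a tᵢ→sᵢ path. The goal is to route as many pairs as possible vertex-disjointly. **Sym-Dir-EDP** is the arc version. An approximation with congestion c may use each vertex (respectively, arc) c times.

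### Previous results

Undirected graphs admit polylogarithmic approximations with constant congestion [Chu, CL, CE13]. For asymmetric demands in digraphs, the problem is n^{Ω(1/c)}-hard to approximate with congestion c [CGKT].

Chekuri and Ene [CE15] proposed symmetric demands as the tractable directed case. They solved the relaxation in which pairs are routed fractionally and left integral routing open. Chekuri, Ene and Pilipczuk [CEP] solved the planar case, and Carpenter, Salmasi and Sidiropoulos [CSS] the minor-free case. To our knowledge, only the polynomial ratio n^{O(1/c)} of randomized rounding was known for general digraphs.

The missing ingredient was a routing structure of size near-linear in the directed treewidth. The known structural results all lose a polynomial factor:

- Directed treewidth O(k⁴⁸ log¹³ k) forces a bramble of size k and congestion 8 [MPRS], and O(k⁹⁶ log²³ k) forces one of congestion 2 [CLNS]. The authors of [MPRS] raise the question whether k² polylog k suffices for some constant congestion.
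- A digraph without k cycles of congestion 4 has a feedback vertex set of size O(k⁴). For congestion 2 the bound is O(k⁶) [MMPRS].
- Strong connectivity polynomial in k suffices to link k pairs with congestion 8 [LS], or even 2 [CLNS].
- A polynomial directed grid theorem, of degree 20,031,568, was recently announced [CILNS].

### New results

A set T is *well-linked* if, for all disjoint A,A′⊆T of equal size, there are |A| vertex-disjoint directed paths from A to A′. Such a family is a *linkage*.

**Theorem 1.** There is an absolute constant C with the following property. Let T be a well-linked set of N≥2 vertices in a digraph D. Let (s₁,t₁),…,(s_ℓ,t_ℓ) be ordered pairs in T, with ℓ ≤ N/(C log^C N). Suppose each vertex occurs at most m times as a source and at most m times as a sink. Then D has sᵢ→tᵢ paths, for all i, of total congestion at most 10+2m. They can be found in randomized polynomial time.

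**Theorem 2.** Sym-Dir-NDP and Sym-Dir-EDP in arbitrary digraphs have randomized polynomial-time polylog(k)-approximations with constant congestion.

**Corollary 3.**

(a) Directed treewidth k² polylog k forces a bramble of size k and congestion 14.

(b) Every digraph has k directed cycles of congestion 12 or a feedback vertex set of size k polylog k.

(c) Strong connectivity k polylog k suffices to link any k pairs of distinct vertices with congestion 12.

Part (a) answers the question of [MPRS], and its exponent 2 is optimal [GM]. The exponent 1 in (b) and (c) is clearly optimal. Our congestion constants are larger than those in the earlier polynomial bounds.

### Method

Galby, Sharma and van der Steenhoven [GSS] exploit the cut symmetry of Eulerian digraphs to import two undirected techniques into parameterized cut problems: treewidth reduction [MOR] and reduction to highly connected pieces. We apply this idea to routing.

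Following [CEP], we first pass to an Eulerian digraph. The treewidth-reduction argument for minimum cuts lets us give it small undirected separators (Section 3). We then find a tree of highly connected clusters (Section 4), adapting ideas from [Chu, CL, CC].

A cluster need not be Eulerian, and may even be acyclic. We therefore glue it to its own reverse along its boundary, which restores cut symmetry. Paths in this double may run backwards, but they change direction only at the few boundary vertices. This gives a small undirected expander whose edges are directed paths (Section 5). Two forests and two linkages then make a large part of it Eulerian (Section 6).

## 2. Preliminaries

We may assume that N is large and even. Logarithms are binary. The notation Õ and Ω̃ hides absolute powers of log N. Parallel arcs are allowed. *Eulerian* means that in-degree equals out-degree at each vertex, and *degree* means their sum.

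We say *edge* when ignoring direction. Write e(Z,Z′) for the number of edges between Z and Z′, and d(Z)=e(Z,V∖Z). For 0<β≤1 we use two undirected notions.

- A set Y is **β-linked** if d(Z) ≥ β·min(|Y∩Z|, |Y∖Z|) for all Z.
- A set U is a **β-cluster** if e(Z,Z′) ≥ β·min(e(Z,V∖U), e(Z′,V∖U)) for each partition (Z,Z′) of U.

Let ∂U be the set of vertices of U with a neighbour outside U. If U is a β-cluster, then ∂U is β-linked in the subgraph induced by U.

We use the following published results, all of which have polynomial-time algorithms.

**(T1) Cut-matching game [KRV].** There is γ=O(log²N) with the following property. On a set of even size at most N, a randomized player names a bisection in each of γ rounds, and an adversary answers with a perfect matching across it. With constant probability, the set is 1-linked in the union of the matchings. (Play the game of [KRV] twice.)

**(T2) Flows and cuts [LR].** Sparsest cut with nonnegative integer vertex weights of total at most N can be approximated within O(log N). Also, let Y be a vertex set in a digraph on at most 2N vertices, and suppose at least φ|Y∩Z||Y∖Z| arcs leave each set Z. Then Ω(φ/log N) units of flow can be sent simultaneously between all ordered pairs of Y under unit arc capacities.

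**(T3) Assignment rounding [LST].** A fractional assignment of jobs to machines can be rounded, within its support, so that each load grows by at most the largest job size.

**(T4) Bounded-degree trees [SL].** A λ-edge-connected multigraph has a spanning tree in which each vertex v has degree at most ⌈2deg(v)/λ⌉+1. This follows from [SL] because the constant vector 2/λ dominates a point of the spanning tree polytope.

**(T5) Confluent flows [CKL+].** Suppose each vertex of a set B can simultaneously send one unit of flow to a set T of N sinks, with at most Λ units meeting any vertex. Then B is covered by vertex-disjoint in-trees, one rooted at each vertex of T, each containing at most Λ(1+ln N) vertices of B.

**Lemma 4 (cut symmetry).** Let A,A′ be disjoint vertex sets in an Eulerian digraph of maximum degree Λ. If every cut separating them has at least c edges, there are at least c/Λ vertex-disjoint A→A′ paths.

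*Proof.* Half the edges of each cut point each way. So there are at least c/2 arc-disjoint A→A′ paths with no internal vertex in A∪A′. Each vertex lies on at most Λ/2 of them. Scale by 2/Λ and use integrality of vertex-capacitated flows. ∎

The next lemma is the standard well-linked decomposition; see [CKS, Chu].

**Lemma 5.** Let d(Z)≤N and 0<ε<1. In polynomial time, Z can be partitioned into Ω(ε/log²N)-clusters R, each with d(R)≤d(Z), with at most εd(Z) edges between different clusters.

*Proof.* Put η=ε/(8 log N). For a current part R, use (T2) to seek a partition (R′,R″) with c<ηb′. Here c=e(R′,R″) and b′=e(R′,V∖R)≤e(R″,V∖R). If none is found, R is an Ω(η/log N)-cluster. Otherwise split R.

After a split, d(R″)≤d(R) and d(R′)≤d(R)/√2. So the nonnegative potential Σ d(R) log d(R) drops by at least b′/2−2c log N ≥ (c/ε) log N. It starts at no more than d(Z) log N. ∎

Routing is easy when the whole graph is small. The use of the local lemma for this purpose goes back to work on expanders such as [BFU].

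**Lemma 6.** Consider an Eulerian digraph with at most 2N vertices, maximum degree Õ(1), and an Ω̃(1)-linked set Y of size Ω̃(N). One can find Y′⊆Y of size Ω̃(N) with the following property. Any list of ordered pairs in Y′, with each vertex in at most three pairs, can be routed so that pairs with no common end receive vertex-disjoint paths.

*Proof.* Let h=|Y|. By cut symmetry and (T2), we can send 1/h units between all ordered pairs of Y with vertex loads Õ(1). Let P(x,z) be a random path drawn from the x→z flow, trivial if x=z. For uniform z∈Y, put

f_x(v) = Pr[v∈P(x,z)] + Pr[v∈P(z,x)],  p(x,y) = Σ_v f_x(v)f_y(v).

There is 1≤Λ=Õ(1) with Σ_x f_x(v)≤Λ for all v. Hence Σ_{x,y} p(x,y) ≤ 2NΛ².

Sample each element of Y with probability ρ=h/(400NΛ²). Discard each sampled x for which the sum of p(x,y) over sampled y≠x exceeds 1/100. The expected number discarded is at most 200ρ²NΛ²=ρh/2. Repeating if necessary, we obtain a remaining set Y′ of size Ω̃(N).

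For each listed pair (x,x′), independently choose a uniform z and follow P(x,z) and then P(z,x′). A bad event is that the walks of two pairs e,e′ with no common end meet. Its probability is at most Σ_{x∈e, y∈e′} p(x,y). So the bad events involving a fixed pair have total probability at most 0.06, and each bad event depends on events of total probability at most 0.12.

The asymmetric local lemma now applies, with weights equal to twice the probabilities. The algorithm of [MT] finds the walks, which we shorten to paths. ∎

## 3. An Eulerian digraph with small separators

Put Δ=4γ.

**Lemma 7.** One can construct a connected Eulerian digraph G of maximum degree at most Δ, whose arcs are copies of arcs of D, with these properties.

**(G1)** T is 1-linked in G.

**(G2)** Let Z⊆V(G) carry nonnegative weights μ with μ(Z)>0 and no vertex of weight more than μ(Z)/2. Then one can find Z′⊆Z with

μ(Z)/4 ≤ μ(Z′) ≤ 3μ(Z)/4  and  d(Z′) ≤ 6Δ²(d(Z)+|Z∩T|).

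*Proof.* Play (T1) on T. For each bisection (A,A′), choose a linkage from A to A′ and one from A′ to A. Answer with the matching given by the first. Let Q₁,…,Q_{2γ} be all these linkages, in order, and let G be their union with multiplicities. Then G is Eulerian, connected, has degree at most Δ, and satisfies (G1).

Call an arc of Q_j *new* if no earlier linkage uses it. We choose Q_j so that its set of new arcs is inclusion-minimal, which takes polynomially many flow computations. Let D_j=Q₁∪…∪Q_j. Every linkage in D_j with the same source and sink sets as Q_j then uses all new arcs of Q_j.

*Levels.* Fix j. Split each vertex v of D_j into an arc v^in→v^out, and form the residual digraph by reversing all arcs used by Q_j. Number its strong components in reverse topological order, and let h(x) be the number of the component containing x. In the split digraph, with the original directions:

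- h does not increase along arcs unused by Q_j;
- h does not decrease along paths of Q_j;
- h strictly increases along each new arc of Q_j.

For the last point, equality would put the reversed arc on a residual cycle. Switching along that cycle would give a linkage avoiding the new arc.

*A directed separator.* Let λ be a μ-weighted median of h(v^out) over v∈Z∩V(D_j). Each path of Q_j has at most one arc entering {h≥λ} and at most one entering {h>λ}. For each path that meets Z, and each such arc, put the vertex of D corresponding to its tail into a set S. Do this for every j.

At most d(Z)+Δ|Z∩T| of our paths meet Z, since each either enters Z or starts in Z∩T. Therefore

|S| ≤ 2(d(Z)+Δ|Z∩T|).

Suppose a strong component C of G[Z]−S has weight more than μ(Z)/2. It has at least two vertices. Let j be largest such that C contains a copy of a new arc of Q_j, so that all arcs of C lie in D_j.

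The split version of C is strongly connected and has no arc entering {h≥λ} or {h>λ}. It thus lies within one of {h<λ}, {h=λ} and {h>λ}. By its weight, it lies in {h=λ}. This is impossible, since h strictly increases along new arcs. So every strong component has weight at most μ(Z)/2.

*An undirected cut.* List the strong components of G[Z]−S in topological order, followed by the vertices of S∩Z. Let Z′ be the shortest prefix of weight at least μ(Z)/4. Its weight is at most 3μ(Z)/4. Every arc entering Z′ comes from outside Z or meets S. Cut symmetry gives d(Z′) ≤ 2(d(Z)+Δ|S|), which proves (G2). ∎

From now on V=V(G), and cuts are taken in G unless stated otherwise.

## 4. A tree of clusters

This section ignores directions.

**Lemma 8.** Given an integer s=Õ(1), one can find s disjoint Ω̃(1)-clusters, each with d(U)≤N/s, and a tree of maximum degree at most 3 on them, such that adjacent clusters are joined by Ω̃(N) edges.

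*Proof.* Put

κ=10⁴s⁸, K=⌊N/κ⌋, W=6Δ²N, q=⌈8κW/K⌉+2.

Thus K=Ω̃(N) and q=Õ(1). Let α=Ω̃(1) be the cluster parameter of Lemma 5 for ε=1/(2q²). Fix T₀⊆T of size K.

Call Z *small* if d(Z)≤K and |Z∩T|≤K. By (G1), a small set satisfies |Z∩T|≤d(Z). A small set is *heavy* if d(Z)>K/4, and *light* otherwise.

**Step 1: a hierarchy.** We recursively split V into two nonempty sets until only singletons remain, keeping d(X)≤4W for every set X produced.

If d(X)<2Δ, split off any vertex. Otherwise give each v∈X weight e({v},V∖X), give all other vertices weight zero, and apply (G2) with Z=V. Both X∩Z′ and X∖Z′ are nonempty and have at most 3W+W boundary edges.

**Step 2: local improvement.** Let 𝒫 be a partition of a set X into small α-clusters. Its *volume* is Σ_{P∈𝒫} d(P). Suppose the volume is less than 2κW.

If a union Z of parts is small and contains at least K/q² edges between distinct parts, replace those parts by the partition of Z from Lemma 5. The new parts are small α-clusters with at most K/(2q²) edges between them. So the volume strictly decreases.

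We can find such a move unless both of the following hold.

**(P1)** Fewer than K edges join distinct light parts.

**(P2)** Every union Z of parts that contains a heavy part has d(Z)+|Z∩T₀| ≥ K/8.

Suppose (P1) fails. Greedily pack the light parts into bins of volume at most K/2, all but one of volume more than K/4. There are at most q bins. Some union of at most two bins contains at least K/q² edges between distinct parts, and this union is small.

Suppose (P2) fails, which minimum-cut computations detect. Then |T∖Z|>7K/8>d(Z), so (G1) gives |Z∩T|≤d(Z), and Z is small. Its heavy part sends more than K/8 edges to other parts in Z, so a move is available.

**Step 3: choosing X.** Process the hierarchy from the leaves upwards, starting with singleton parts. At each set, combine the partitions of its two children and apply moves until (P1) and (P2) hold. Stop at the first set X whose resulting volume is at least κW, or at X=V if this never happens. All volumes encountered are below 2κW.

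In the first case d(X)+K≤5W. In the second, d(X)=0 and the volume is at least Σ|P∩T|=N≥κK. In both cases the final partition 𝒫 has

volume ≥ (κ/5)(d(X)+K).  (1)

It has fewer than q−1 heavy parts.

**Step 4: absorbing light parts.** Call a light part L *attached* if at least half of its boundary edges go to heavy parts. By (P1), the other light parts have total volume at most 2d(X)+4K.

Call a heavy part P *eligible* for an attached part L if e(L,P)≥d(L)/(4q). At least d(L)/4 edges go from L to eligible parts. Treat L as a job of size d(L), and distribute it over its eligible parts in proportion to e(L,P). Each P receives load at most 4d(P)≤4K. By (T3), we can assign each attached part to one eligible part, with all loads at most 5K.

The *region* U_P is the union of P and the parts assigned to it. Its parts have total volume at most 6K, so d(U_P)≤6K≤N/s. By (1), the number of regions is at least

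(κ/5−4)(d(X)+K)/(6K).  (2)

We claim that each region U=U_P is an α/(5q)-cluster. Let (Z,Z′) partition U, with c=e(Z,Z′). For a part R⊆U, let c_R count the cut edges inside R, and put b_R(Z)=e(Z∩R,V∖R). Name the sides so that b_P(Z)≤c_P/α.

Call a light part L⊆U *bad* if b_L(Z)>c_L/α. In that case b_L(Z′)≤c_L/α. An edge between P and a bad L has its P-end in Z, or has its L-end in Z′, or is cut. So there are at most c/α such edges in total. By eligibility, the bad parts have volume at most 4qc/α. Hence e(Z,V∖U) ≤ Σ_R b_R(Z) ≤ 5qc/α, which proves the claim.

**Step 5: the tree.** Contract each region to a node. Contract all other vertices to a node o, which we create even if there are none. For each t∈T₀ that lies in a region, add an edge from o to that region.

By (P2), this multigraph is K/8-edge-connected. It has at most q nodes. Regions have degree at most 7K, and o has degree at most 3d(X)+5K.

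Delete every class of parallel edges of size below K/(4q²). A cut contains at most q²/4 classes, so the graph remains K/16-edge-connected. By (T4), it has a spanning tree in which regions have degree at most 225 and o has degree at most 162(d(X)+K)/K. By (2), some component of this tree minus o has at least (κ/5−4)/972 ≥ s⁸ nodes.

Root that component, and recursively keep only the two largest child subtrees of each node. Of n nodes, at least n^{1/8} survive. Indeed, if those subtrees have sizes x⁸≥y⁸, then

n ≤ 1+x⁸+255y⁸ ≤ (1+x+y)⁸,

and induction applies. Finally, remove leaves until exactly s nodes remain. Adjacent regions are joined by at least K/(4q²)=Ω̃(N) edges of G. ∎

## 5. An undirected expander made of directed paths

**Lemma 9.** One can find a set B⊆V and a family of directed paths in G with ends in B, called *segments*, such that:

1. |B|≤N, and B is Ω̃(1)-linked in G.
2. The segments have congestion at most 6.
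3. Let H be the undirected multigraph on B with one edge joining the ends of each segment. Then H has an Ω̃(1)-linked set of size Ω̃(N).

*Proof.* Put r=⌈2Δ ln N⌉ and apply Lemma 8 with s=2γr. Let β=Ω̃(1) be the cluster parameter. Let B be the union of the sets ∂U over the s clusters, so |B|≤N.

Root the tree at a leaf, and let U₀,…,U_{2s−2} be a closed walk from the root that traverses each tree edge twice. The root occurs twice, and each other cluster occurs as many times as its degree. Call a non-root cluster *spare* if its degree is at most 2. At most s/2−1 nodes have degree 3, so at least γr clusters are spare.

**Matchings.** For each i≥1 we find a matching Mᵢ between U_{i−1} and Uᵢ whose set Yᵢ of ends in Uᵢ is ½-linked in G[Uᵢ]. All these matchings will have the same size w=Ω̃(N). We use the grouping technique of [CKS].

Start with any matching of size Ω̃(N) between the two clusters. Its set Y of ends in Uᵢ is β-linked in G[Uᵢ], so it lies in one component. Put g=⌈1/β⌉. From a rooted spanning tree of that component, repeatedly cut off a minimal rooted subtree containing at least g vertices of Y. Each such group contains at most Δg vertices of Y, so there are Ω̃(N) groups. Keep one vertex of Y from each group, with its matching edge.

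A cut of G[Uᵢ] with c edges splits at most c groups. One side has at most c/β vertices of Y, hence at most c whole groups and at most 2c kept vertices. So the kept set is ½-linked. Trim all the matchings to a common size w.

**An observation.** Suppose disjoint vertex sets are arranged in a tree, and each has a marked subset that is β-linked within it. Suppose adjacent sets are joined by a matching of w edges between marked vertices. Then:

(∗) A cut with c<βw/2 edges has a side with at most c/β marked vertices.

To see this, give each set a majority side according to its marked vertices. In total, at most c/β<w/2 marked vertices lie on minority sides. If two adjacent sets had different majority sides, more than w/2>c edges of their matching would be cut. So all majority sides agree, which proves (∗).

Applied to the clusters with B marked, (∗) proves statement 1, because w=Ω̃(N) and |B|≤N.

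**Doubles.** The *double* Û of a cluster U consists of a copy of G[U] and a copy with all arcs reversed, with the two copies of each vertex of ∂U identified. Call these vertices *glued*.

The double is Eulerian. An unglued vertex is balanced because G is Eulerian, and at a glued vertex the two imbalances cancel. Its maximum degree is at most 2Δ.

**Strands.** Take disjoint copies of Û₀,…,Û_{2s−2}. Join copy i−1 to copy i by the edges of Mᵢ, each in both directions. The result is Eulerian and has degree O(Δ).

By (∗), with the glued vertices marked, at least βw/2 edges are needed to separate the ends of M₁ in the first copy from the ends of M_{2s−2} in the last. Lemma 4 gives Ω̃(N) vertex-disjoint paths between these sets. Keep an even number of them, and call them *strands*. There are at most N strands.

Each strand R uses an edge of every Mᵢ, so it contains a vertex yᵢ(R)∈Yᵢ in copy i. For fixed i, these vertices are distinct.

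**Connectors.** As in [RZ, Chu], we play (T1), here on the set of strands. Each round uses r fresh spare clusters.

Suppose that, during a round, a strands on each side of the bisection are still unmatched. Take an unused spare cluster Uᵢ and a new copy of Ûᵢ. Consider the two sets of a vertices yᵢ(R) belonging to the unmatched strands. Since Yᵢ is ½-linked, a cut separating these sets has at least a/2 edges in each half of the double. Lemma 4 gives at least a/(2Δ) vertex-disjoint paths between them. Call these paths *connectors*, and match the corresponding strands.

After r clusters, at most (N/2)(1−1/(2Δ))^r<1 strands per side are unmatched. So each round produces a perfect matching.

**Segments.** Cut every strand and connector at all its glued vertices. Each piece is an edge of some Mᵢ or lies in one half of a double. After reversal if necessary, it is a directed path in G with ends in B. These paths are the segments.

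We used at most three doubles of each cluster, and the paths in each double are vertex-disjoint. In one double, a vertex of U∖∂U has two copies, each on at most one piece. A vertex of ∂U has one copy, on at most two pieces. This proves statement 2.

In H, the strands and connectors become edge-disjoint walks. Let Y₀ consist of the vertices y₁(R). Suppose a cut of H has at least j vertices of Y₀ on each side. By (T1), at least j matched pairs R,R′ have y₁(R) and y₁(R′) on opposite sides. For each such pair, one of R, R′ and their connector contains a cut edge. Each edge is charged at most γ times. So Y₀ is (1/γ)-linked in H, which proves statement 3. ∎

## 6. Proof of Theorem 1

**Attaching B to T.** We claim that some Λ=Õ(1) satisfies

|Z∩B| ≤ Λ(d(Z)+|Z∩T|)  for all Z⊆V.  (3)

If |Z∩B|≤1, this follows from connectivity. Otherwise apply (G2) with unit weights on Z∩B. The resulting cut has at least |Z∩B|/4 vertices of B on each side. Since B is Ω̃(1)-linked, d(Z′)=Ω̃(|Z∩B|), and the upper bound in (G2) gives (3).

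Give each arc capacity 2Λ, and let each vertex of T absorb Λ units. By (3), cut symmetry and the max-flow min-cut theorem, all vertices of B can simultaneously send one unit to T. Stop each flow path at its first vertex of T. Vertex loads are Õ(1).

By (T5), B is covered by disjoint in-trees rooted at T, each containing Õ(1) vertices of B. The same argument in the reversed digraph gives such a family of out-trees. For v∈B, let a(v) and b(v) be the roots of its out-tree and in-tree. So a(v) reaches v, and v reaches b(v).

Define a digraph F with nodes t⁺ and t⁻ for each t∈T. Its arcs are

- a(v)⁺→b(v)⁻ for each v∈B, and
- a(u)⁺→b(v)⁻ for each segment from u to v.

Each arc represents a directed walk in D between the corresponding vertices of T. The walk uses only the out-tree of its tail, the in-tree of its head, and its segment, if any. The maximum degree of F is Õ(1).

A cut of F induces a cut of H by placing each v on the side of a(v)⁺. If the edge of a segment from u to v is cut in H, then a(u)⁺b(v)⁻ or a(v)⁺b(v)⁻ is cut in F. Each edge of F is charged at most six times. The fibres of a have size Õ(1), so the linked set of Lemma 9 has a subset of size Ω̃(N) on which a is injective. The image of that subset is Ω̃(1)-linked in F.

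**A subdivided expander.** Apply Lemma 6 to F with each edge replaced by two opposite arcs, obtaining Y′. Take a cubic bipartite expander Q with Ω̃(N) vertices and 4|V(Q)|≤|Y′|. Replace each edge e=xy of Q by a path x,x_e,y_e,y. Identify the resulting vertices with distinct elements of Y′, and route all resulting edges by Lemma 6.

For x∈V(Q), take the union of the three routes ending at x. These connected sets are pairwise disjoint. The routes of the middle edges x_e y_e are also pairwise disjoint, and each meets exactly the sets of x and y. So Q is a minor of the underlying graph of F. Since Q is cubic, F contains a subdivision J₀ of Q. Its branch vertices are Ω(1)-linked in J₀.

**Restoring balance.** Give J₀ the directions it has in F. Traverse each subdivided edge from the first colour class of Q to the second. Give arcs traversed forwards multiplicity 1, and arcs traversed backwards multiplicity 2.

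At every node, out-degree minus in-degree is now divisible by 3. Each node is a source t⁺ or a sink t⁻, so its degree is 3 or 6. Place one or two tokens on it accordingly. Sources and sinks carry equally many tokens in total.

Whenever t⁻ and t⁺ both have a token, remove one from each and add three arcs t⁻→t⁺. These arcs represent the trivial walk at t.

The remaining sink and source tokens give two multisets in T of equal size, with disjoint supports and multiplicities at most 2. Split each multiset into two sets by listing equal elements consecutively and assigning them alternately. Since T is well-linked, two linkages in D join the sink tokens bijectively to the source tokens. For each of these *return paths*, from t to u say, add three arcs t⁻→u⁺ representing it.

The resulting digraph J is Eulerian, has at most 2N nodes, and has degree at most 12. It contains J₀, so it has an Ω(1)-linked set of size Ω̃(N).

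**Disjoint paths in J give congestion 10 in D.** The walk represented by a path of J can contain a given vertex v only if the path uses one of the following:

- the node t⁺ whose out-tree contains v;
- the node t⁻ whose in-tree contains v;
- an arc representing one of at most six segments through v;
- an arc representing one of at most two return paths through v.

All arcs representing the same segment or return path are parallel. So, in a vertex-disjoint family, each of these ten objects is used by at most one path.

**Routing the pairs.** Apply Lemma 6 to J. The resulting set has size Ω̃(N). If C is large enough, it contains 2ℓ nodes whose corresponding vertices of T are distinct and differ from all sᵢ and tᵢ. Call ℓ of these vertices *entrances* and the others *exits*.

Partition the list of sources into at most m sets without repetitions, and link each set to its own set of entrances. Similarly, link the exits to the sinks using at most m linkages. Pair i now has its own entrance xᵢ and exit yᵢ.

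By Lemma 6, J has vertex-disjoint paths from the node of xᵢ to the node of yᵢ, for all i. Concatenating gives sᵢ→tᵢ walks in D of congestion at most 10+2m, which we shorten to paths.

All steps take polynomial time, and the randomized ones jointly succeed with constant probability. The output can be checked, so repetition amplifies the success probability. ∎

## 7. Consequences

**Proof of Theorem 2.** We use the well-linked decomposition of Chekuri and Ene [CE15]; see also [CEP]. There is an absolute integer a for which it computes, in polynomial time, vertex-disjoint subgraphs D_j and matchings 𝓜_j of demand pairs in D_j such that:

- Σ|𝓜_j| ≥ OPT/polylog k;
- any two disjoint, equally large sets of ends of 𝓜_j can be joined bijectively in D_j by paths of congestion at most a.

Replace each vertex of D_j by a copies with the same in- and out-neighbours. One designated copy of each end of 𝓜_j gives a well-linked set. Theorem 1 with m=1 routes |𝓜_j|/polylog k pairs in both directions. If 𝓜_j has bounded size, route a single pair instead. Projecting back gives congestion at most 12a.

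For Sym-Dir-EDP, pass to the line digraph. For each end v of each pair, add a private terminal, with arcs to the arcs leaving v and from the arcs entering v. Then apply the vertex version. ∎

**Proof of Corollary 3.** We use two standard facts about a digraph of directed treewidth t. It has a well-linked set of size Ω(t) [Reed]. Also, for every vertex set X, one can delete O(t+1) vertices so that each remaining strong component contains at most half of X [JRST, Reed].

(a) Assume k≥3. In a well-linked set of size k² polylog k, choose distinct vertices t_{ij}=t_{ji}, one for each pair i≠j in {1,…,k}. For each i, request paths joining the vertices t_{ij}, j≠i, in a cyclic order. Theorem 1 with m=2 routes all requests with congestion 14. The resulting k closed walks pairwise intersect, so they form a bramble.

(b) Let ν(D) be the largest size of a family of cycles of congestion at most 12. Allowing repeated cycles changes this by a factor of at most 12, so we allow them. Let τ(D) be the minimum size of a feedback vertex set, and assume ν(D)≥1.

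Routing a pair in both directions produces a cycle. So Theorem 1 and the two facts give Λ=polylog(2ν(D)) such that every subdigraph D′ containing a cycle has balanced separators, in the above sense, of size at most Λν(D′).

Delete such a separator for a minimum feedback vertex set, and recurse in the strong components that still contain cycles. The value of τ at least halves at each level. The components on one level are disjoint, so that level deletes at most Λν(D) vertices. Hence τ(D) ≤ Λν(D)(1+log τ(D)), which gives τ(D) ≤ ν(D) polylog(2ν(D)).

(c) By Menger's theorem, every set of N vertices in an N-strongly connected digraph is well-linked. Extend the 2k given vertices to such a set, with N=k polylog k, and apply Theorem 1 with m=1. ∎

We have not optimized the powers of the logarithm. Whether congestion 2 suffices, as in undirected graphs, remains open.
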